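\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\room}{\operatorname{room}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\hy}{\widehat{y}}
\newcommand{\Reserve}{\textsc{Reserve}}

\title{Balanced Allocations with a Small Cache:\\ Every Slot Is Worth a Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the allocation of $m$ balls into $n$ bins when each ball may use one of $d$ random bins or one of $D$ bins remembered in a cache. Earlier work on this model analyzed the greedy rule and obtained a gap (maximum minus average load) of order $\log\log n$. We determine what the \emph{best} rule can guarantee in the heavily loaded case.

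Write $\log^{(k)}$ for the $k$-fold iterated logarithm. The smallest gap that can be guaranteed with high probability at every step $m\ge n\log^{11}n$ is $\Theta(\log^{(D+1)}n)$ for $d=1$, and $\log_d\log^{(D+1)}n\pm O(1)$ for $d\ge2$. So one sample and two slots give a gap of $O(\log\log\log n)$, and each further slot gives another exponential improvement. A constant gap is attainable with $\log^*n$ slots and requires $\log^*n-O(1)$ of them. The upper bound for $d=1$ tolerates any constant bias in the sampling distribution. The lower bounds hold for all strategies, including those that see every load.

For exponentially distributed ball weights, the optimal gap is $\Theta(\log^{(D)}n)$ for $d=1$ and $\Theta(\log^{(D+1)}n)$ for $d\ge2$. These results answer a question of Los, Sauerwald and Sylvester (SODA 2023) on non-greedy use of the cache.
\end{abstract}

\section{Introduction}

In a balanced allocation process, $m$ balls arrive one at a time and each is placed irrevocably into one of $n$ bins. The quality of the allocation is measured by the \emph{gap}, the amount by which the maximum load exceeds the average load.

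Suppose each ball goes to the least loaded of $d\ge2$ uniformly sampled bins. Azar, Broder, Karlin and Upfal~\cite{ABKU99} showed that the gap is then $\log_d\log n\pm O(1)$ for $m=n$, and that no other way of choosing among the samples does better. Berenbrink, Czumaj, Steger and V\"ocking~\cite{BCSV06} extended the upper bound to the heavily loaded case, where $m$ is arbitrary. V\"ocking's asymmetric scheme~\cite{V03} improves the constant, but not the order $\log\log n$.

\paragraph{Memory Setting.} Shah and Prabhakar~\cite{SP02} added a cache. Each ball may go to one of $d$ fresh samples or to one of $D$ cached bins, and $D$ of these bins are then kept for the next ball. Their rule is greedy: use the lightest bin and keep the lightest bins. Mitzenmacher, Prabhakar and Shah~\cite{MPS02} proved that, for $m=n$, one sample and one slot already give a gap of order $\log\log n$.

Los, Sauerwald and Sylvester~\cite{LSS22,LSS23} treated the heavily loaded case. For $d=D=1$ they showed that the greedy gap is $\Theta(\log\log n)$ for all $m\ge n$. Their upper bound holds for every \emph{$(a,b)$-biased} sampling distribution, meaning that each bin has probability between $\frac1{an}$ and $\frac bn$, for constants $a,b\ge1$. Without a cache, such a bias can make the gap diverge~\cite{W07}. For weighted balls they obtained a bound of $O(\log n)$.

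\paragraph{Beyond the Greedy Rule.} In all these results a slot is worth about as much as an extra sample. The paper~\cite{LSS23} ends by pointing out that only greedy rules have been studied. It suggests that, with a larger cache and weighted balls, it might pay to keep a strongly underloaded bin in the cache. This raises the question of how small a gap a cache of size $D$ can achieve. To our knowledge, no bound of $o(\log\log n)$ was known in this model for any constants $d$ and $D$.

\subsection{Our Results}

Let $\log x:=\max\{1,\log_2x\}$. We write $\log^{(k)}$ for its $k$-fold iterate, and $\log^kn$ for $(\log n)^k$. Let $\log^*n$ be the least $k$ with $\log^{(k)}n=1$. Throughout, $d$, $a$, $b$ and the weight distribution are fixed, and $n$ is sufficiently large. The cache size $D$ may depend on $n$, and constants do not depend on $D$ unless we say so.

The upper bounds come from an explicit process, \Reserve, defined in Section~\ref{sec:proc}. It uses only the average load and the labels and loads of the sampled and cached bins. It does not know $m$ or the sampling distribution.

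\begin{thm}\label{thm:upper}
There is a constant $\kappa$ such that, for unit weights and every $m\ge n\log^{11}n$, \Reserve\ satisfies the following with probability at least $1-n^{-3}$.
\begin{enumerate}
\item[(i)] If $d=1$, $D\ge2$ and sampling is $(a,b)$-biased, then $\Gap(m)\le2\log^{(D+1)}n+\kappa$.
\item[(ii)] If $d\ge2$, $D\ge1$ and sampling is uniform, then $\Gap(m)\le\log_d\log^{(D+1)}n+\kappa$.
\end{enumerate}
\end{thm}

For example, two choices and a single cached bin give a gap of $\log_2\log\log n+O(1)$. No strategy does better.

\begin{thm}\label{thm:lower}
There is a constant $\kappa$ with the following property. Consider any strategy with $d$ uniform samples, $D\ge1$ slots and unit weights, and any $t_0\ge0$. With probability at least $1-n^{-1}$, some $m\in[t_0,t_0+n\log^4n]$ has
\[
\Gap(m)\ge\begin{cases}\kappa^{-1}\log^{(D+1)}n-\kappa&\text{if }d=1,\\ \log_d\log^{(D+1)}n-\kappa&\text{if }d\ge2.\end{cases}
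\]
\end{thm}

By a union bound, no smaller gap can be guaranteed with probability $1-n^{-3}$ at every step. Two consequences follow. First, the number of slots needed for a constant gap is $\log^*n\pm O(1)$. Second, for $d=D=1$, the $O(\log\log n)$ bound of~\cite{LSS23} has the best possible order among all strategies. Thus the greedy rule loses only a constant factor with one slot, and it is the second slot that breaks the $\log\log n$ barrier.

Now let the balls have independent weights distributed as $W$, where
\begin{equation}\label{eq:W}
W>0,\qquad\E[W]=1,\qquad\E[e^{\lambda W}]<\infty\ \text{ for some constant }\lambda>0 .
\end{equation}
A strategy sees the weight of a ball before placing it. For exponential weights the heaviest of $n$ balls weighs about $\ln n$, and the bounds in~\cite{PTW15,LSS23} are of this order. A cache removes this obstacle too.

\begin{thm}\label{thm:weighted}
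Let $G:=\log^{(D)}n$ if $d=1$, and $G:=\log^{(D+1)}n$ if $d\ge2$. There is a constant $\kappa$ such that the following hold.
\begin{enumerate}
\item[(i)] Let $W$ satisfy \eqref{eq:W}. In both settings of Theorem~\ref{thm:upper} and for every $m\ge n\log^{11}n$, \Reserve\ has $\Gap(m)\le\kappa G$ with probability at least $1-n^{-3}$.
\item[(ii)] Let $W$ be exponential, sampling uniform and $D\ge1$. For every strategy and every $t_0\ge0$, with probability at least $1-n^{-1}$ some $m\in[t_0,t_0+n\log^4n]$ has $\Gap(m)\ge\kappa^{-1}G-\kappa$.
\end{enumerate}
\end{thm}

Some warm-up period is unavoidable, since in this model the lightly loaded case is the harder one.

\begin{prop}\label{prop:light}
For constants $d,D\ge1$ there is a constant $\kappa$ such that every strategy with uniform samples and unit weights has $\Gap(n)\ge\kappa^{-1}\log\log n$ with probability at least $1-n^{-1}$.
\end{prop}

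\subsection{Challenges and Techniques}

\Reserve\ deliberately keeps a few bins far below the average and uses them to absorb rare overflows. One difficulty is that an overflow helps only if a suitable deep bin is already in the cache. Another is that the deep bins must recover, and their deficit must not disturb the other bins. We handle the second point with a potential function on \emph{clipped} heights, under which absorbing an overflow costs no more than a greedy placement.

The lower bounds must cover strategies that starve bins in arbitrary ways. They rest on a conservation law: if the gap stays below $g$, then in the long run bins of depth more than $K$ can receive only an $O(g/K)$ fraction of the balls. A slot that is used often is therefore often shallow, and a shallow slot is occasionally exhausted. We use this to disable the slots one at a time.

Several tools come from earlier work. The hyperbolic cosine potential is due to Peres, Talwar and Wieder~\cite{PTW15}. Its use with two smoothing parameters comes from~\cite{LS22,LSS23}, and the analysis of a cache over runs of constant length comes from~\cite{LSS23}. Layered induction was introduced in~\cite{ABKU99} and adapted to heavy loads in~\cite{BCSV06,TW14}.

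\subsection{Further Related Work}

Passing overflow to smaller and smaller structures is familiar from multilevel hashing~\cite{BK90} and from stashes~\cite{KMW09}. There the overflow area is separate storage that can be addressed at will. Here it consists of ordinary bins, which have to be found by sampling.

With a \emph{variable} number of samples per ball, a threshold that moves with the average gives a constant gap~\cite{BKSS13}. We also use such a threshold, but with a fixed number of samples. The papers~\cite{AGL10,BM12} study a different notion of memory, the number of bits available for storing loads. Feldheim, Gurel-Gurevich and Li~\cite{FGL21} distinguish guarantees at all times from guarantees at one known time. Our lower bounds concern the former.

\subsection{Road Map}

Section~\ref{sec:not} defines the model and the process, and Section~\ref{sec:outline} outlines the upper bounds. These are proved in Sections~\ref{sec:base} and~\ref{sec:layers}. Section~\ref{sec:lower} proves the lower bounds and can be read independently of Sections~\ref{sec:outline}--\ref{sec:layers}. Section~\ref{sec:concl} lists open problems, and the appendix states two standard tools.

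\section{Notation}\label{sec:not}

\subsection{Basic Definitions}

Ball $t\ge1$ has weight $w^t$ and is placed in step $t$. Unit weights are the case $W\equiv1$ of \eqref{eq:W}. \emph{Time} $t$ is the moment after step $t$, and $\F^t$ is the history up to then. The load $x_i^t$ of bin $i$ is the total weight it has received. Its \emph{height} is $y_i^t:=x_i^t-\frac1n\sum_kx_k^t$, and $\Gap(t):=\max_iy_i^t$.

We split the change of heights in a step with weight $w$ into two parts. The \emph{placement} adds $w$ to one height. The \emph{shift} then subtracts $w/n$ from all heights.

\subsection{Processes}\label{sec:proc}

A \emph{strategy} maintains a cache of at most $D$ bins, which is initially empty. In step $t$ it sees $w^t$ and $d$ independent samples. It places the ball into a sampled or cached bin, and then chooses the new cache from among the sampled and cached bins. Its decisions may depend on the whole history and on private randomness.

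\paragraph{Parameters of \Reserve.} When $d\ge2$ we put $a=b=1$. Let $J_0:=D-1$ if $d=1$, and $J_0:=D$ if $d\ge2$. Let $q_*$ be a sufficiently large constant. It is chosen after the constants $\alpha,C_0,C_1,C_2,\beta_0,u_0$ below, none of which depends on it.

Put $Q_0:=n$ and $Q_{k+1}:=\lceil\log Q_k\rceil^{10}$. Let $J\ge1$ be the largest index $J\le J_0$ with $Q_1,\dots,Q_J\ge q_*$, and set $q_j:=Q_{J+1-j}$. Then $q_{J+1}=n$, and for $1\le j\le J$,
\begin{equation}\label{eq:q}
q_j\ge q_*,\qquad q_j=\lceil\log q_{j+1}\rceil^{10},\qquad2q_j^3\le q_{j+1}^{1/2}.
\end{equation}
Induction on $k$ gives $\log Q_k\le C\log^{(k+1)}n$ for any $C$ with $C\ge10\log(C+1)+10$. If $J<J_0$, then $Q_{J+1}<q_*$, so $q_1=Q_J$ is bounded by a constant. In either case,
\begin{equation}\label{eq:q1}
\log q_1=O(\log^{(J_0+1)}n).
\end{equation}

Fix disjoint sets of bins $R_1,\dots,R_J$, the \emph{reserves}, with $|R_j|=\lceil n/q_j^2\rceil$. Bins in $R_j$ have \emph{offset} $o_i:=q_j$. All other bins are \emph{ordinary} and have $o_i:=0$. Writing $r:=\sum_j|R_j|/n$, we have
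\[
q_1^{-2}\le r\le2q_1^{-2}\qquad\text{and}\qquad\sum_io_i\le n .
\]

The last parameter is a \emph{ceiling} $h>0$, which is fixed in Lemma~\ref{lem:stage0}. The \emph{effective height} $\hy_i$ is the point of the interval $[y_i,y_i+o_i]$ closest to $h$. A reserve bin is \emph{rested} if $y_i+o_i\le h$.

\begin{framed}
\noindent\underline{\Reserve\ Process:}\\
Slot $j\in[J]$ holds only bins of $R_j$. If $d=1$, there is also a slot $0$, which may hold any bin. Empty slots are skipped. A ball of weight $w$ is handled as follows.
\begin{itemize}
\item \textsf{Stage $0$.} The \emph{proposal} $i^*$ is a bin of least effective height among the samples and, if $d=1$, the bin in slot $0$. If $\hy_{i^*}+w\le h$, place the ball in $i^*$. Otherwise the ball \emph{leaves stage $0$}.
\item \textsf{Stage $j=1,\dots,J$.} A ball that left stage $j-1$ is placed in the bin $c$ of slot $j$ if $y_c+w\le h$. Otherwise it \emph{leaves stage $j$}.
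\item A ball that leaves stage $J$ \emph{fails} and is placed in $i^*$.
\item \textsf{Update} (using the new heights). Slot $j\ge1$ keeps the least loaded among its bin and the samples lying in $R_j$. Slot $0$ keeps whichever of its bin and the sample has the smaller effective height.
\end{itemize}
\end{framed}

Three facts follow directly from the definitions.
\begin{enumerate}
\item[(F1)] The effective height $\hy_i$ is a non-decreasing $1$-Lipschitz function of $y_i$. It equals $y_i+o_i$ when it is below $h$, and $y_i$ when it is above $h$. Also $\hy_i\ge y_i$, and the mean of the $\hy_i$ lies in $[0,1]$.
\item[(F2)] After a ball that does not fail, the receiving bin has height at most $h$. If a ball does not leave stage $j-1$ and lands in $R_j$, then the receiving bin is rested afterwards. Ordinary bins receive balls only as proposals.
\item[(F3)] Let $d=1$, let $t<s\le s'$, and let $i$ be the sample of step $s$. Then the proposal in step $s'$ has effective height at most $\hy_i^{\,t}+w^{t+1}+\dots+w^{s'-1}$.
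\end{enumerate}
For (F3), note that after step $s$ the bin in slot $0$ is no higher than $i$. In each later step, the effective height held in slot $0$ grows by at most the weight of that step.

\section{Outline of the Proof of the Upper Bounds}\label{sec:outline}

Stage $0$ is the greedy rule applied to effective heights. It therefore keeps the bins of $R_j$ about $q_j$ below the others. This raises the other bins by only $\sum_io_i/n\le1$.

\paragraph{Base Case.} We first show that the effective heights have exponential tails at all times, whatever happens in the reserve slots.

\paragraph{Layered Induction.} For unit weights we sharpen these to doubly exponential tails. We stop as soon as the fraction of high bins is $O(q_1^{-2})$, which takes only $O(\log\log q_1)$ layers. This determines $h$, and makes the probability of leaving stage $0$ at most $q_1^{-7/2}$.

\paragraph{Induction over Slots.} Suppose balls reach slot $j$ at rate at most $q_j^{-7/2}$. The reserve $R_j$ sheds load at rate about $q_j^{-2}$, so most of its bins are rested. A rested bin is then sampled about every $q_j^2$ steps, and it has room for $q_j$ units of weight. Slot $j$ therefore overflows with probability at most $\exp(-q_j^{1/5})$, which is small enough for slot $j+1$. After the last slot the probability is polynomially small in $n$, and the gap is at most $h$.

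\section{Proof of the Base Case}\label{sec:base}

For $\alpha>0$, define
\[
\phi(u):=e^{\alpha u}+e^{-\alpha u},\qquad f(u):=e^{\alpha u}-e^{-\alpha u},\qquad\Gamma^t:=\Gamma^t(\alpha):=\sum_i\phi(\hy_i^{\,t}).
\]
Then $\phi'=\alpha f$, $f'=\alpha\phi$ and $\phi(u+v)\le e^{\alpha|v|}\phi(u)$. In particular,
\begin{equation}\label{eq:lip}
|f(u+v)-f(u)|\le\alpha|v|e^{\alpha|v|}\phi(u).
\end{equation}

\subsection{Expectation Bound on the Hyperbolic Cosine Potential}

\begin{lem}\label{lem:gini}
Let $\alpha\le1/4$. Let $X,X'$ be independent copies of a finitely supported random variable with mean in $[0,1]$. Then $\E|f(X)-f(X')|\ge(\E[\phi(X)]-4)/5$.
\end{lem}

\begin{proof}
Let $M$ be a median of $X$, and put $H:=\E|f(X)-f(M)|$. A median minimizes the mean absolute deviation, so $H\le\E|f(X)-f(X')|$.

We claim that $|f(M)|\le4H+2$. This is clear if $|M|\le2$. Suppose $M>2$. Then $\theta:=\Pr[X<0]\le1/2$, and the negative part of $X$ satisfies $\E[X^-]\ge M/2-1$. The function $f$ is convex on $[0,\infty)$ with $f(0)=0$, so Jensen's inequality gives
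\[
H\ge\E[f(X^-)]\ge\theta f\Big(\frac{M-2}{2\theta}\Big)\ge\frac12f(M-2).
\]
Hence $f(M)\le e^{2\alpha}(f(M-2)+1)\le4H+2$. For $M<-2$, apply the same argument to $-X$.

Finally, $\E[\phi(X)]\le\E|f(X)|+2\le H+|f(M)|+2\le5H+4$.
\end{proof}

\begin{lem}\label{lem:drift}
There are constants $k\in\mathbb N$, $C_1>0$ and $0<\alpha_0\le\min\{1/4,\lambda/2\}$ such that, for all $\alpha\le\alpha_0$, $h>0$ and $t\ge0$,
\[
\E[\Gamma^{t+k}\mid\F^t]\le\Big(1-\frac{\alpha}{2n}\Big)\Gamma^t+C_1\alpha(1+re^{\alpha h}).
\]
\end{lem}

\begin{proof}
Condition on $\F^t$. Write $w_s:=w^{t+s}$, $S:=w_1+\dots+w_k$ and $\bar f:=\frac1n\sum_if(\hy_i^{\,t})$. If $d\ge2$, let $Y_s$ be the minimum of $\hy_i^{\,t}$ over the samples $i$ of step $t+s$. If $d=1$, take the minimum over the samples of steps $t+1,\dots,t+s$. The $Y_s$ are independent of the weights. By (F1) and (F3), the proposal in step $t+s$ satisfies $\hy_{i^*}+w_s\le Y_s+S$.

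\emph{Placements.} Suppose the placement in step $t+s$ raises an effective height from $u$ to $u'$. By convexity, $\Gamma$ changes by at most $(u'-u)\alpha f(u')$.

If the ball is placed in stage $0$, then $u'-u=w_s$ and $u'=\hy_{i^*}+w_s$. Otherwise $\hy_{i^*}+w_s>h>0$, while $0\le u'-u\le w_s$ and $u'\le\hy_{i^*}+w_s$. In both cases the change is at most $\alpha w_sf(\hy_{i^*}+w_s)$. By \eqref{eq:lip}, this is at most
\[
\alpha w_sf(Y_s+S)\le\alpha w_sf(Y_s)+\alpha^2w_sSe^{\alpha S}\phi(Y_s).
\]

\emph{Shifts.} The shift moves an effective height from $u$ to some $u'\in[u-w_s/n,u]$. We have $u'=u-w_s/n$, unless the bin lies in a reserve and $u'\le h$. In that exceptional case, $\phi(u')\le\phi(u-w_s/n)+\alpha e^{\alpha h}w_s/n$.

For bin $i$, the interval $[u-w_s/n,u]$ lies within distance $S$ of $\hy_i^{\,t}$. By the mean value theorem and \eqref{eq:lip}, the shift changes $\Gamma$ by at most
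\[
-\alpha w_s\bar f+\alpha^2w_sSe^{\alpha S}\,\Gamma^t/n+\alpha w_sre^{\alpha h}.
\]

We have $\E[\phi(Y_s)]\le dkb\,\Gamma^t/n$ and $\E[S^2e^{\lambda S/2}]<\infty$. Summing over $s$ gives
\begin{equation}\label{eq:run}
\E[\Gamma^{t+k}]-\Gamma^t\le\alpha\sum_{s=1}^k\big(\E[f(Y_s)]-\bar f\big)+O_k(\alpha^2)\,\frac{\Gamma^t}n+\alpha kre^{\alpha h}.
\end{equation}

\emph{The main term.} Let $\nu(u)$ be the fraction of bins with $\hy_i^{\,t}>u$, and let $k_0:=\lceil4ab^2\rceil$. We claim that $\Pr[Y_s>u]\le\nu(u)^2$ whenever $s>k_0$. This is clear for $d\ge2$. For $d=1$, writing $\nu=\nu(u)$,
\[
\Pr[Y_s>u]\le\min\{b\nu,\;1-(1-\nu)/a\}^s .
\]
If $\nu\le b^{-2}$, this is at most $(b\nu)^4\le\nu^2$. Otherwise it is at most $e^{-4b^2(1-\nu)}\le e^{-4(1-\nu)/\nu}\le\nu^4$. This proves the claim.

Let $X,X'$ be the effective heights at time $t$ of two independent uniform bins. For $s>k_0$, the claim and Lemma~\ref{lem:gini} give
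\[
\E[f(Y_s)]-\bar f\le-\int f'(u)\,\nu(u)(1-\nu(u))\,du=-\frac12\E|f(X)-f(X')|\le-\frac{\Gamma^t/n-4}{10}.
\]
For $s\le k_0$, comparing $Y_s$ with a single sample gives $\E[f(Y_s)]-\bar f\le(b+1)\Gamma^t/n$.

Choose $k\ge k_0+10(k_0(b+1)+1)$. Then the sum in \eqref{eq:run} is at most $-\Gamma^t/n+k$. The lemma follows with $C_1=k$ once $\alpha_0$ is small enough.
\end{proof}

\subsection{Hyperbolic Cosine Potential Concentration}

From now on, $\alpha:=\alpha_0/20$ and $\Gamma:=\Gamma(\alpha)$.

\begin{lem}[Base Case]\label{lem:base}
There is a constant $C_0$ such that, if $re^{\alpha h}\le1$, then $\Pr[\Gamma^t>C_0n]\le n^{-7}$ for every $t\ge0$.
\end{lem}

\begin{proof}
We have $e^{\alpha_0h}\le r^{-20}$, which is polylogarithmic in $n$, and $\Gamma^0(\alpha_0)\le2n(1+re^{\alpha_0h})$. Iterating Lemma~\ref{lem:drift} therefore gives $\E[\Gamma^t(\alpha_0)]\le n^2$ whenever $k\mid t$.

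Fix such a $t$ and let $s\le k$. Let $S$ be the total weight of the next $k$ balls. Over the next $s$ steps the effective heights change by at most $2S$ in total, and each by at most $S$. So
\[
|\Gamma^{t+s}-\Gamma^t|\le2\alpha Se^{\alpha S}\max_i\phi(\hy_i^{\,t}).
\]
Here $S$ is independent of $\F^t$, and $\max_i\phi(\hy_i^{\,t})^{20}\le2^{20}\,\Gamma^t(\alpha_0)$. Hence
\begin{equation}\label{eq:inc}
\|\Gamma^{t+s}-\Gamma^t\|_{20}=O(n^{1/10}).
\end{equation}

Put $\xi_i:=\Gamma^{ik}-\E[\Gamma^{ik}\mid\F^{(i-1)k}]$ and $\theta:=1-\alpha/(2n)$. Unrolling Lemma~\ref{lem:drift} from $\Gamma^0\le4n$ gives
\[
\Gamma^{Nk}\le(4+4C_1)n+\sum_{i=1}^N\theta^{N-i}\xi_i .
\]
By \eqref{eq:inc}, $\|\xi_i\|_{20}=O(n^{1/10})$. Also $\sum_i\theta^{2(N-i)}=O(n)$. By Lemma~\ref{lem:burk}, the last sum has $L^{20}$-norm $O(n^{3/5})$, so it exceeds $n$ with probability $O(n^{-8})$. One more use of \eqref{eq:inc} covers the times between multiples of $k$. We can take $C_0:=4C_1+6$.
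\end{proof}

\section{Proof of the Layered Induction}\label{sec:layers}

Let $\nu^t(u)$ be the fraction of bins with $\hy_i^{\,t}>u$. Fix $m\ge n\log^{11}n$, and put $m_*:=m-\lfloor n\log^{11}n\rfloor$. Let $\mathcal E$ be the event that the following three statements hold in the window $[m_*,m]$.
\begin{enumerate}
\item[(E1)] $\Gamma^t\le C_0n$ at all times. In particular, $\nu^t(u)\le C_0e^{-\alpha u}$ for all $u$.
\item[(E2)] Any $N\ge n$ consecutive balls have total weight at least $3N/4$.
\item[(E3)] The conclusion of Lemma~\ref{lem:count} holds on every interval of at least $n$ steps, for each of the $O(\log n)$ sequences of events to which we apply it below.
\end{enumerate}
Those sequences are defined without reference to $\mathcal E$. Provided that $re^{\alpha h}\le1$, Lemmas~\ref{lem:base} and~\ref{lem:count} and a Chernoff bound give $\Pr[\mathcal E]\ge1-n^{-5}$.

\subsection{Choosing the Ceiling}

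\begin{lem}\label{lem:stage0}
There are a ceiling $h$ with $re^{\alpha h}\le1$ and events $\mathcal G_0^t\in\F^t$ with the following properties.
\begin{enumerate}
\item[(a)] Given $\F^{t-2}$, the probability that ball $t$ leaves stage $0$ and that $\mathcal G_0^{t-2}\cap\mathcal G_0^{t-1}$ holds is at most $q_1^{-7/2}$.
\item[(b)] On $\mathcal E$, the event $\mathcal G_0^t$ holds for all $t\in[m_*+n\log n,m]$.
\item[(c)] For general weights, $h=O(\log q_1)$. For unit weights, $h\le2\log\log q_1+O(1)$ if $d=1$, and $h\le\log_d\log q_1+O(1)$ if $d\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{General weights.} Take $h:=\ln(1/r)/\alpha$ and $\mathcal G_0^t:=\{\Gamma^t\le C_0n\}$. Then (b) and (c) are immediate, and $\mathcal G_0^t$ implies $\nu^t(0.9h)\le C_0r^{0.9}$.

Suppose that ball $t$ leaves stage $0$ and that $w^{t-1},w^t\le h/20$. Then two samples had effective height above $0.9h$ when they were drawn. For $d\ge2$ these are two samples of step $t$. For $d=1$ they are the samples of steps $t-1$ and $t$, by (F3).

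Moreover, $\Pr[W>h/20]=O(r^{\lambda/\alpha_0})=O(r^2)$. So the probability in (a) is $O(r^{1.8})=O(q_1^{-3.6})$, which is at most $q_1^{-7/2}$ for large $q_*$.

\emph{Unit weights.} Let $\bar d:=\max\{d,2\}$. Let $\delta:=1$ if $d=1$, and $\delta:=0$ otherwise. For $u\ge0$ and $r\le\beta\le1/e$, consider the event
\[
\mathcal A^t(u,\beta):=\{\text{the proposal of step $t$ has }\hy_{i^*}>u+\delta\}\cap\{\nu^{t-2}(u)\le\beta,\ \nu^{t-1}(u)\le\beta\}.
\]
As above, it requires $\bar d$ samples of effective height above $u$. Hence $\Pr[\mathcal A^t(u,\beta)\mid\F^{t-2}]\le(b\beta)^{\bar d}$.

Let $\Lambda:=\lceil\bar d\ln(1/\beta)/\alpha\rceil$. Suppose $\mathcal E$ holds, and $\nu^s(u)\le\beta$ for all $s\in[t-\Lambda n-2,t]\subseteq[m_*,m]$. Consider an ordinary bin with $y_i^t>u+\delta+1$. If it received a ball in the last $\Lambda n$ steps, and the last such ball came in step $s$, then $\mathcal A^s(u,\beta)$ occurred. If it received none, then its height at time $t-\Lambda n$ exceeded $\Lambda$. By (E3) and (E1),
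\begin{equation}\label{eq:layer}
\nu^t(u+\delta+1)\le r+3\Lambda(b\beta)^{\bar d}+C_0e^{-\alpha\Lambda}\le r+C_2\beta^{\bar d}\ln(1/\beta)
\end{equation}
for a constant $C_2$.

Let $\beta_0$ be a small constant, and let $u_0\ge0$ be a constant with $C_0e^{-\alpha u_0}\le\beta_0$. For large $q_*$ we have $\beta_0>2r$. Define
\[
u_{\ell+1}:=u_\ell+\delta+1,\qquad\beta_{\ell+1}:=\max\{2r,\;2C_2\beta_\ell^{\bar d}\ln(1/\beta_\ell)\},
\]
and let $\ell^*$ be the first index with $\beta_{\ell^*}=2r$. Before that index, $L_\ell:=\ln(1/\beta_\ell)$ satisfies
\[
L_{\ell+1}=\bar dL_\ell-\ln(2C_2L_\ell)\ge\bar dL_\ell\,(1-L_\ell^{-1/2}).
\]
For small $\beta_0$, the $L_\ell$ thus grow geometrically and $\sum_\ell L_\ell^{-1/2}\le1/2$. It follows that $L_\ell\ge\bar d^{\,\ell}L_0/2\ge\bar d^{\,\ell}$ for $\ell<\ell^*$. Hence $\ell^*\le\log_{\bar d}\ln(1/r)+1$.

Set $h:=u_{\ell^*}+\delta+1$ and $\mathcal G_0^t:=\{\nu^t(u_{\ell^*})\le2r\}$. Then (c) holds, and $re^{\alpha h}\le1$ for large $q_*$. The event in (a) is $\mathcal A^t(u_{\ell^*},2r)$, which has probability at most $(2br)^2\le q_1^{-7/2}$.

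For (b), (E1) gives $\nu^t(u_0)\le\beta_0$ throughout the window. Now apply \eqref{eq:layer} with $(u_\ell,\beta_\ell)$ for $\ell=0,\dots,\ell^*-1$. Each application delays the starting time by $O(n\log\log n)$, so the total delay is less than $n\log n$.
\end{proof}

\subsection{Induction over the Slots}

Let $T_0:=2$ and $T_j:=2q_j^3$. For $1\le j\le J$, let $\mathcal G_j^t$ be the event that $\mathcal G_{j-1}^t$ holds and at least half of $R_j$ is rested at time $t$. For $0\le j\le J$, let
\[
\mathcal L_j^t:=\{\text{ball $t$ leaves stage $j$}\}\cap\bigcap_{s=t-T_j}^{t-1}\mathcal G_j^s .
\]

\begin{lem}\label{lem:leak}
For $1\le j\le J$ and $t\ge T_j$, we have $\Pr[\mathcal L_j^t\mid\F^{t-T_j}]\le q_{j+1}^{-7}$.
\end{lem}

\begin{proof}
Write $q:=q_j$. By induction, or by Lemma~\ref{lem:stage0}(a) if $j=1$,
\begin{equation}\label{eq:prev}
\Pr[\mathcal L_{j-1}^s\mid\F^{s-T_{j-1}}]\le q^{-7/2}.
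\end{equation}
Also $T_{j-1}\le q^{1/2}$ by \eqref{eq:q}.

Call a step a \emph{refresh} if its first sample is a rested bin of $R_j$. Define the \emph{excess} of a bin $i\in R_j$ as $(y_i+q-h)^+$. By (F2), an excess grows only through a ball that left stage $j-1$, and by at most the weight of that ball. An update never increases the excess held in slot $j$.

Suppose step $s<t$ is a refresh and ball $t$ leaves stage $j$. The excess in slot $j$ at time $t-1$, plus $w^t$, is then more than $q$. So the balls among $s,\dots,t$ that left stage $j-1$ have total weight more than $q$. Consequently, $\mathcal L_j^t$ implies one of the following three events.
\begin{enumerate}
\item No step $s\in(t-q^3,t)$ is a refresh, although $\mathcal G_j^{s-1}$ holds for each of them. This has probability at most $(1-\frac1{2aq^2})^{q^3-1}\le e^{-q/(4a)}$.
\item Some ball in $(t-q^3,t]$ weighs more than $q^{1/4}$. This has probability $O(q^3e^{-\lambda q^{1/4}})$.
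\item At least $q^{3/4}$ of the events $\mathcal L_{j-1}^s$ with $s\in(t-q^3,t]$ occur. Then $k':=\lceil q^{1/4}\rceil$ of them occur at steps that are congruent modulo $T_{j-1}$. There are at most $q^{3k'}$ choices for these steps. By \eqref{eq:prev} and successive conditioning, each choice has probability at most $q^{-7k'/2}$. The total is at most $q^{-k'/2}$.
\end{enumerate}
All three bounds hold conditionally on $\F^{t-T_j}$. Since $q\ge q_*$, their sum is at most $\exp(-q^{1/5})\le\exp(-\log^2q_{j+1})\le q_{j+1}^{-7}$.
\end{proof}

Put $m_0:=m_*+n\log n$ and $m_j:=m_{j-1}+5q_jn$. Note that $m_J=m_*+O(n\log^{10}n)$.

\begin{lem}\label{lem:rested}
On $\mathcal E$, the event $\mathcal G_j^t$ holds for all $0\le j\le J$ and all $t\in[m_j,m]$.
\end{lem}

\begin{proof}
The case $j=0$ is Lemma~\ref{lem:stage0}(b). Let $j\ge1$ and $t\in[m_j,m]$, and consider the last $N:=4q_jn$ steps up to time $t$.

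By induction, whenever a ball $s$ among these leaves stage $j-1$, the event $\mathcal L_{j-1}^s$ occurs. By \eqref{eq:prev} and (E3), there are at most $3q_j^{-7/2}N=12q_j^{-5/2}n$ such balls.

Take a bin of $R_j$ that received none of these balls and is not rested at time $t$. By (F2), it received no ball at all in these $N$ steps. By (E2), its height at time $t-N$ exceeded $h-q_j+3q_j\ge2q_j$. By (E1), there are at most $C_0e^{-2\alpha q_j}n$ such bins.

Altogether, at most $(12q_j^{-5/2}+C_0e^{-2\alpha q_j})n\le|R_j|/2$ bins of $R_j$ are not rested.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:upper} and~\ref{thm:weighted}(i)}

Let $N:=\lceil n\log^2n\rceil$, and recall that $q_{J+1}=n$. By Lemma~\ref{lem:leak}, with probability at least $1-n^{-3}$, the event $\mathcal E$ holds and no $\mathcal L_J^t$ with $t\in(m-N,m]$ occurs. Since $m-N-T_J\ge m_J$, Lemma~\ref{lem:rested} then shows that none of the last $N$ balls fails.

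Suppose some bin has $y_i^m>h$. By (F2), it received none of these balls. By (E2), $y_i^{m-N}>\frac34\log^2n$, which contradicts (E1). Hence $\Gap(m)\le h$. The stated bounds follow from Lemma~\ref{lem:stage0}(c) and \eqref{eq:q1}. \qed

\section{Proofs of the Lower Bounds}\label{sec:lower}

In this section sampling is uniform, the weights are unit or exponential, and the strategy is arbitrary. We may assume that $D\le\log^*n$, since otherwise the claims are trivial. We may also round $t_0$ up to a multiple of $n$.

Let $g$ be an integer with $g_0\le g\le\log n$, where $g_0\ge10$ is a large constant. Let $T:=\lceil\log n\rceil^3$, except in the proof of Proposition~\ref{prop:light}, where $T:=1$. The \emph{window} is the set of times $t_0,\dots,t_0+Tn-1$. We assume that
\begin{equation}\label{eq:assume}
\Gap(t)\le g\qquad\text{for all }t\in[t_0,t_0+Tn],
\end{equation}
and derive a contradiction when $g$ is too small. The \emph{depth} of bin $i$ is $z_i^t:=g-y_i^t$. Under \eqref{eq:assume}, depths are non-negative and have mean $g$.

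The contradiction is derived on the intersection of the following three events, which has probability at least $1-n^{-1}$.
\begin{enumerate}
\item[(C1)] The balls of the window have total weight at most $2Tn$.
\item[(C2)] Every count of \emph{hits} defined below is within $n^{2/3}$ of the sum of the corresponding conditional probabilities. Each hit is a condition on the state at time $t$ and on the samples and weight of step $t+1$. It is specified by at most five integers in $[0,n]$, so Azuma's inequality and a union bound apply.
\item[(C3)] The martingale in the proof of Lemma~\ref{lem:tent} ends below $n$.
\end{enumerate}

\subsection{Two Conservation Laws}

\begin{lem}[Deep bins are rarely used]\label{lem:deep}
Let $0<\rho\le1$, $T\ge g/\rho$ and $K:=\lceil4g/\rho\rceil$. Then at most $2\rho Tn$ balls of the window have weight at least $1$ and go to a bin of depth more than $K$.
\end{lem}

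\begin{proof}
Consider $\sum_i(z_i-K/2)^+$, which lies in $[0,gn]$. No placement increases it, and each placement counted in the lemma decreases it by at least $1$. After any step, at most $2gn/K$ bins have depth more than $K/2$. So the shift for a ball of weight $w$ increases the sum by at most $2gw/K$. By (C1), the count is at most $gn+4gTn/K\le2\rho Tn$.
\end{proof}

With only one sample, the cache must often help bins of typical depth.

\begin{lem}\label{lem:tent}
Let $d=1$ and $T=\lceil\log n\rceil^3$. At no fewer than $Tn/(100g)$ times of the window, the cache contains a bin of depth at most $12g$.
\end{lem}

\begin{proof}
Call such times \emph{shallow}. Define
\[
\psi(z):=(6g-|z-5g|)^+,\qquad\Theta^t:=\sum_i\int_{z_i^t}^\infty\psi(z)\,dz\in[0,36g^2n].
\]
The function $\psi$ is $1$-Lipschitz and supported on $[-g,11g]$. Let $\bar\psi:=\frac1n\sum_i\psi(z_i^t)$.

The shift for a ball of weight $w$ changes $\Theta$ by at most $-w\bar\psi+2w^2/n$. Placing the ball at depth $z$ adds $F(z,w):=\int_0^w\psi(z-s)\,ds\ge0$. If the receiving bin is cached, this is at most $6gw$ at a shallow time, and at most $6g(w-g)^+$ at any other time. Note that $\E[6g(W-g)^+]\le6ge^{-g}\le0.01$.

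It remains to bound the contribution of the sample. We have
\[
\E[F(z,W)]=\int_0^\infty\psi(z-s)\Pr[W>s]\,ds .
\]
Put $\mu:=\E[W^2]/2\in\{\frac12,1\}$. For every $z$, the integral is at most $\psi(z)+\mu$. For $0\le z\le4g$ we have $\psi(z-s)\le\psi(z)-\min\{s,g\}$, so the integral is at most $\psi(z)-0.9\mu$. At least three quarters of the bins have depth at most $4g$. Hence the sample contributes at most $\bar\psi-0.2$ in expectation. Altogether,
\[
\E[\Theta^{t+1}-\Theta^t\mid\F^t]\le-0.1+6g\cdot\mathbf 1\{t\text{ is shallow}\}.
\]

In every state, $|\Theta^{t+1}-\Theta^t|\le12g\,w^{t+1}$. By Lemma~\ref{lem:burk} with $p=4$, the martingale $\sum_t(\Theta^{t+1}-\E[\Theta^{t+1}\mid\F^t])$ ends below $n$, except with probability $O(g^4T^2/n^2)$. This is (C3).

If $H$ is the number of shallow times, we obtain $-36g^2n\le-0.1Tn+6gH+n$. Since $T\ge1000g^2$, it follows that $H\ge Tn/(100g)$.
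\end{proof}

\subsection{Exhausting the Cache}

Let the weights be unit. Define the \emph{level} of bin $i$ as $\eta_i^t:=x_i^t-\lfloor t/n\rfloor$. Under \eqref{eq:assume} it is an integer that is at most $g$. A \emph{round} is a set of times with the same value of $\lfloor t/n\rfloor$. Within a round, levels do not decrease. Let $N_\ell^t$ be the number of bins of level at least $\ell$. Since the mean level is non-negative,
\begin{equation}\label{eq:start}
\sum_{\ell=0}^gN_\ell^t=\sum_i(\eta_i^t+1)^+\ge n .
\end{equation}

Fix $\ell\in[0,g]$, and give each cached bin $c$ the \emph{value} $(\ell-\eta_c^t)^+$. This is at most its depth. Pad the list of values with zeros to length $D$, and let $\room_{j,\ell}^t$ be the sum of its $j$ smallest entries.

For $p,u\in(0,1]$ and integers $j,A,\ell\ge0$, we say that the tuple $(j,A,\ell,p,u)$ \emph{occurs} if at least $uTn$ times of the window satisfy
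\[
\room_{j,\ell}^t\le A\qquad\text{and}\qquad N_\ell^t\ge pn .
\]
A tuple with $A<0$, $\ell>g$ or $j>D$ does not occur. The \emph{rate} of the tuple is $\rho:=2^{-d-4}up^d$. The tuple is \emph{admissible} if $\rho\ge n^{-1/4}$ and $A\le n$, and in addition $T\ge g/\rho$ when $j<D$.

\begin{lem}\label{lem:moves}
Let $\gamma:=1$ if $j=0$, and $\gamma:=g$ otherwise. If an admissible tuple $(j,A,\ell,p,u)$ occurs, then so does one of the following.
\begin{enumerate}
\item[(L)] $(j,\;A+j,\;\ell+1,\;\rho/\gamma,\;u/2)$, a \emph{level move}.
\item[(R)] $(j,\;A-1,\;\ell,\;p,\;\rho)$, a \emph{room move}.
\item[(S)] $(j+1,\;A+\lceil4g/\rho\rceil,\;\ell,\;p,\;\rho)$, a \emph{slot move}.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the times that witness the given tuple. If at least half of them have $N_{\ell+1}^t\ge\rho n/\gamma$, then (L) occurs, because $\room_{j,\ell+1}^t\le\room_{j,\ell}^t+j$.

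Otherwise, let $U$ be the set of witnessing times with $N_{\ell+1}^t<\rho n/\gamma$. Then $|U|\ge uTn/2$, and at each $t\in U$ at least $pn/2$ bins have level exactly $\ell$. Call $t\in U$ a \emph{hit} if all samples of step $t+1$ have level exactly $\ell$. By (C2), the number of hits is at least
\[
\frac{uTn}2\Big(\frac p2\Big)^d-n^{2/3}=8\rho Tn-n^{2/3}\ge7\rho Tn .
\]
Discard the at most $T\le\rho Tn$ hits that are the last time of a round.

Call a remaining hit \emph{absorbed} if the ball goes to a bin of level exactly $\ell$ (when $j=0$), or of level at least $\ell$ (when $j\ge1$). An absorbed hit adds $1$ to $N_{\ell+1}$ when $j=0$, and to $\sum_i(\eta_i-\ell)^+\le gN_{\ell+1}$ when $j\ge1$. In either case this quantity does not decrease within a round, and it is below $\rho n$ at all times of $U$. So each round has at most $\rho n+1\le2\rho n$ absorbed hits.

At least $4\rho Tn$ hits remain. In each of them the ball goes to a cached bin $c$ that was not sampled. If $j\ge1$, then $c$ has positive value.

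Suppose first that $j\ge1$ and that, in at least $\rho Tn$ of these hits, the value of $c$ is at most the $j$-th smallest value. The placement then lowers $\room_{j,\ell}$ by $1$. The cache update cannot raise it again, because all samples have value $0$. Also $N_\ell$ does not decrease. So the times $t+1$ witness (R).

Otherwise, in at least $3\rho Tn$ hits, either $j=0$ or the value of $c$ exceeds the $j$-th smallest value. This forces $j<D$. It also gives $\room_{j+1,\ell}^t\le A+z_c^t$. By Lemma~\ref{lem:deep}, at least $\rho Tn$ of these hits have $z_c^t\le\lceil4g/\rho\rceil$. They witness (S).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

We start from a tuple that occurs and apply Lemma~\ref{lem:moves} repeatedly. Call the tuples with first coordinate $j$ \emph{phase} $j$. A phase contains at most $g$ level moves, and hence finitely many room moves. There are at most $D$ slot moves. So the sequence must end. We obtain a contradiction by showing that every tuple we can reach is admissible.

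Write
\[
\sigma:=\log_2(1/\rho)=\log_2(1/u)+d\log_2(1/p)+d+4 .
\]

\paragraph{Growth within a phase $j\ge1$.} A level move changes $\sigma$ to at most
\[
(d+1)\sigma+1+d\log_2g\le(2d+2)\max\{\sigma,\log_2g\}.
\]
A room move or slot move leaves $p$ unchanged and adds $d\log_2(1/p)+d+4\le\sigma$ to $\sigma$. So $k$ consecutive room moves multiply $\sigma$ by at most $k+1$, and a slot move at most doubles it.

Suppose the phase starts with parameters $A$, $\ell$ and $\sigma$, and put $B:=g-\ell$. The phase has at most $B$ level moves. It has at most $A+jB$ room moves, and these form at most $B+1$ runs. By the AM--GM inequality, every tuple of the phase has $\log_2(1/\rho)$ at most
\begin{equation}\label{eq:phase}
\max\{\sigma,\log_2g\}\cdot(2d+2)^B\Big(1+j+\frac A{B+1}\Big)^{B+1}.
\end{equation}

Let $M_j:=\max\{2^\sigma,A+j+1,g\}$, evaluated at the first tuple of phase $j$. Then $M_j\ge2^{d+4}\ge\max\{32,2d+2\}$. Let $s_j$ be the larger of $M_j$ and \eqref{eq:phase}. We have
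\begin{equation}\label{eq:s}
s_j\le M_j^{2B+2}.
\end{equation}
Throughout the phase, the second coordinate is at most $A+jg\le s_j^2$. After a slot move, therefore,
\[
M_{j+1}\le\max\{2^{2s_j},\;2s_j^2+4s_j2^{s_j}\}=2^{2s_j}.
\]
Combining this with \eqref{eq:s} and $s_j\ge\max\{g,32\}$ gives
\[
s_{j+1}^3\le2^{(12g+12)s_j}\le2^{s_j^3}.
\]

Now suppose that
\begin{equation}\label{eq:need}
3\log_2s_1\le\log^{(D+1)}n .
\end{equation}
Then $s_j^3\le\log^{(D-j+1)}n$ for $1\le j\le D$. In particular, $s_j^3\le\log n$, which gives $\rho\ge n^{-1/4}$ and $A\le n$ in every phase. For $j<D$ we have $s_j^3\le\log\log n$, which gives $g/\rho\le s_j2^{s_j}\le T$. So all tuples in phases $1,\dots,D$ are admissible. It remains to reach phase $1$ and to bound $s_1$.

\paragraph{The start for $d=1$.} By \eqref{eq:start}, $N_0^t\ge n/(g+1)$ at all times. By Lemma~\ref{lem:tent}, the tuple
\[
\Big(1,\;12g,\;0,\;\frac1{g+1},\;\frac1{100g}\Big)
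\]
occurs. Here $B=g$ and $A/(B+1)\le12$, so \eqref{eq:phase} gives $\log_2s_1=O(g)$. Thus \eqref{eq:need} holds whenever $Cg\le\log^{(D+1)}n$, for a suitable constant $C$.

\paragraph{The start for $d\ge2$.} By \eqref{eq:start}, at every time some $\ell\ge0$ has $N_\ell^t\ge2^{-\ell-1}n$. By the pigeonhole principle, $(0,0,\ell,2^{-\ell-1},2^{-\ell-1})$ occurs for some $\ell$.

Phase $0$ has no room moves, and it has $\gamma=1$. So its tuple at level $\ell$ has $u=2^{-\ell-1}$, and $\mu_\ell:=\log_2(1/p)$ satisfies
\[
\mu_{\ell+1}=d\mu_\ell+\ell+d+5 .
\]
Dividing by $d^{\ell+1}$ and summing shows that $\mu_\ell=O(d^\ell)$. Hence $\sigma=O(d^\ell)$ at level $\ell$.

If the slot move out of phase $0$ happens at level $\ell$, then $\log_2M_1=O(d^\ell+\log g)$. By \eqref{eq:s},
\[
\log_2s_1=O\big((g-\ell+1)(d^\ell+\log g)\big)=O(d^g).
\]
Suppose that $Cd^g\le\log^{(D+1)}n$, for a suitable constant $C$. Then \eqref{eq:need} holds. The tuples of phase $0$ are also admissible, because they satisfy $\log_2(g/\rho)=O(d^g)$, and so $g/\rho\le\log n$.

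\medskip
In both cases, take the largest integer $g$ that satisfies the stated condition. If there is none with $g\ge g_0$, the theorem is trivial for large $\kappa$. Otherwise \eqref{eq:assume} fails with probability at least $1-n^{-1}$. \qed

\subsection{Proof of Proposition~\ref{prop:light}}

Take $t_0=0$ and $T=1$. All levels in the window are non-negative, so $(D,0,0,1,1)$ occurs. By \eqref{eq:phase}, every tuple reached from it has $\sigma\le2^{O(g)}$ and $A\le Dg$, where the implied constant now depends on $D$.

For $g=\lfloor c\log\log n\rfloor$ with a small constant $c>0$, all these tuples are admissible, which is a contradiction. So with probability at least $1-n^{-1}$, some $t\le n$ has $\Gap(t)>g$. Finally, $\Gap(n)\ge\Gap(t)-1$. \qed

\subsection{Proof of Theorem~\ref{thm:weighted}(ii)}

Let $W$ be exponential. For an integer $K\ge2g$, say that $(j,K,u)$ \emph{occurs} if, at no fewer than $uTn$ times of the window, at most $D-j$ cached bins have depth more than $K$. Put
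\[
\rho:=2^{-d-2}ue^{-2K},\qquad K':=\lceil4g/\rho\rceil\ge K .
\]

Suppose that $(j,K,u)$ occurs and $\rho\ge n^{-1/4}$. Call a witnessing time a \emph{hit} if the next ball weighs more than $2K$ and all its samples have depth at most $2g$. At least half of the bins have depth at most $2g$. So by (C2) there are at least $4\rho Tn-n^{2/3}\ge3\rho Tn$ hits.

By \eqref{eq:assume}, the ball of a hit goes to a bin of depth at least $2K(1-1/n)>K$. This bin is not a sample, so it is cached. In particular, $j<D$. If also $T\ge g/\rho$, then by Lemma~\ref{lem:deep} at least $\rho Tn$ hits use a cached bin with depth in $(K,K']$. Hence $(j+1,K',\rho)$ occurs.

Let $Z_j:=16\max\{K,1/u\}$ for the tuple with first coordinate $j$. Since $K\ge2g\ge2g_0$ and $g_0$ is large,
\[
1/\rho\le K'\le2^{Z_j/4},\qquad\text{and hence}\qquad Z_{j+1}\le2^{Z_j}.
\]
Suppose that $Z_j\le\log^{(D-j+1)}n$ for the starting tuple. Then this inequality holds for all later tuples as well. It implies $\rho\ge n^{-1/4}$ throughout, and $g/\rho\le K'\le\log n\le T$ while $j<D$. So we reach a tuple with $j=D$ and $\rho\ge n^{-1/4}$, which we have just seen is impossible.

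The tuple $(0,2g,1)$ always occurs, and it has $Z_0=32g$. So \eqref{eq:assume} fails if $32g\le\log^{(D+1)}n$. For $d=1$, Lemma~\ref{lem:tent} shows that $(1,12g,\frac1{100g})$ occurs, and it has $Z_1=1600g$. So in that case \eqref{eq:assume} fails if $1600g\le\log^{(D)}n$. \qed

\section{Conclusions}\label{sec:concl}

In the heavily loaded case, memory is far more powerful than choice. Going from two samples to any constant number changes the optimal gap by a constant factor, whereas each additional slot replaces it by its logarithm.

Three questions remain open. First, for $d=1$ our bounds differ by a constant factor. Second, we have not determined the optimal gap between $m=n$ and $m=n\log^{11}n$, and we made no attempt to optimize the exponent $11$. Third, our lower bounds concern the largest gap in a short window. A strategy that has to perform well at only one known time, or only at most times, may be able to do better.

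\appendix
\section{Elementary Tools and Inequalities}

The first lemma is Burkholder's square function inequality~\cite{B73}, followed by Minkowski's inequality.

\begin{lem}\label{lem:burk}
For every $p\ge2$ there is a constant $B_p$ such that every martingale difference sequence $\xi_1,\dots,\xi_N$ satisfies $\|\sum_i\xi_i\|_p\le B_p(\sum_i\|\xi_i\|_p^2)^{1/2}$.
\end{lem}

\begin{lem}\label{lem:count}
Let $\mathcal A^t\in\F^t$ be events with $\Pr[\mathcal A^t\mid\F^{t-\tau}]\le\varepsilon$, where $\tau$ and $1/\varepsilon$ are at most $\log^{O(1)}n$. In any given interval of $N\ge n$ steps, at most $3\varepsilon N$ of these events occur, except with probability $e^{-\sqrt n}$.
\end{lem}

\begin{proof}
Split the interval into residue classes modulo $\tau$. Within each class, the number of events that occur is stochastically dominated by $\operatorname{Bin}(\lceil N/\tau\rceil,\varepsilon)$. By a Chernoff bound, it exceeds $3\varepsilon N/\tau$ with probability $e^{-\Omega(\varepsilon N/\tau)}$. A union bound over the $\tau$ classes completes the proof.
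\end{proof}

\end{document}
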